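\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}
\setenumerate{label={\normalfont(\roman*)},itemsep=3pt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\renewcommand{\S}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\mc}{\mathcal}
\newcommand{\n}{\nabla}
\newcommand{\e}{\varepsilon}
\renewcommand{\d}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Branch points with logarithmic decay]{On the existence of branch points with logarithmic decay\\ for minimal submanifolds}
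\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider stationary integral varifolds in Euclidean space, near points where a tangent cone is a plane. The known regularity theorems at such points give convergence to the plane at a power rate. We show that in general there is no such rate, even for an isolated singularity of multiplicity two. More precisely, we construct an embedded four-dimensional minimal submanifold of a punctured ball in $\R^8$ whose tangent cone is a double plane, and whose distance to this plane at scale $r$ is of order $r\,|\log r|^{-1/2}$. Its shape is given, to leading order, by non-trivial Jacobi fields along a branched cover of $\S^3$.
\end{abstract}

\maketitle

\section{Introduction}

This note is about singularities of critical points of the $m$-dimensional area in $\R^{m+n}$. We work with integral varifolds $V$, that is, $m$-rectifiable sets with positive integer multiplicities, and we write $\|V\|$ for the area measure; see \cite{SimonGMT} for the basic theory. One calls $V$ \textit{stationary} if
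\[
\int \dv_V Y \d\|V\|=0
\]
for every compactly supported smooth vector field $Y$. By the monotonicity formula, a stationary varifold has a density at each point, and its dilations about that point subconverge to \textit{tangent cones}. We are interested in the simplest cones:

\begin{definition}
A point is a \textit{flat point of multiplicity $Q$} if one of the tangent cones of $V$ there is an $m$-plane with multiplicity $Q\geq 1$. A singular flat point is called a \textit{branch point}.
\end{definition}

The case $Q=1$ is described by the following classical result.

\begin{theorem}[Allard \cite{Allard}]\label{thm:allard}
Near a point of density one, a stationary integral varifold is an embedded real-analytic minimal submanifold, taken with multiplicity one.
\end{theorem}

For $Q\geq2$ branch points do occur, as the complex curve $\{w^2=z^3\}$ shows. A basic problem is to decide how fast $V$ becomes flat near them. Placing the point at the origin, one measures this by the \textit{excess}
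\[
\E(V,r):=\inf_L\ \frac1{r^{m+2}}\int_{B_r}\dist^2(X,L)\d\|V\|(X)\,,
\]
where $L$ ranges over all affine $m$-planes. A power bound on the excess makes the tangent plane unique, and it is the usual first step in the study of the branch set.

\begin{definition}
A flat point is \textit{slow} if there is no $\alpha>0$ such that $\E(V,r)=O(r^\alpha)$ as $r\to0$.
\end{definition}

Slow flat points have been excluded in several classes. White \cite{White} did so for two-dimensional area-minimizing currents, and Minter and Wickramasekera \cite{MW} for stable hypersurfaces without classical singularities of density less than $Q$. Becker-Kahn, Minter and Wickramasekera \cite{BMW} treated stationary varifolds near a double plane under a topological hypothesis, which holds for two-valued Lipschitz graphs. For area-minimizing currents of any dimension, De Lellis and Skorobogatova \cite{DS} attach to each branch point a \textit{singularity degree}, which is at least one, and they obtain a power rate when it exceeds one. The remaining branch points form an $\mc H^{m-2}$-null set \cite{DMS}; see also the independent work of Krummel and Wickramasekera \cite{KW}. To our knowledge, it has remained open whether slow flat points exist at all, even among stationary varifolds. We show that they do.

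Write $X=(z,w)\in\C^2\times\C^2=\R^8$ and $\Pi:=\{w=0\}$. Our example is modelled on the one-homogeneous, two-valued map
\begin{equation}\label{eq:phi}
\phi(z):=\pm\big(\zeta_1\zeta_2,\ \zeta_1\bar\zeta_2\big)\,,\qquad\text{where }\ \zeta_1^2=z_1\,,\quad \zeta_2^2=z_2\,.
\end{equation}

\begin{theorem}[Existence of slow flat points]\label{thm:main}
There are $r_0>0$ and a properly embedded, oriented, four-dimensional minimal submanifold $\Sigma$ of $B_{r_0}\setminus\{0\}\subset\R^8$ with the following properties.
\begin{enumerate}
\item\label{it:cone} $\Sigma$ is stationary in $B_{r_0}$, and its only tangent cone at $0$ is $\Pi$ with multiplicity two.
\item\label{it:shape} Over every small $z\neq0$ there are points of $\Sigma$. They are symmetric under $w\mapsto-w$, and they are all of the form $(z,\e\phi(z))$ with
\[
\e=(1+o(1))\sqrt{\frac{\pi}{|\log|z||}}\qquad\text{uniformly as }z\to0\,.
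\]
\item\label{it:rate} There are constants $c,C>0$ such that, as $r\to0$,
\[
\E(\Sigma,r)=\frac{\pi^4+o(1)}{6\,|\log r|}\,,\qquad
\frac{c}{|\log r|^2}\leq\frac{\mc H^4(\Sigma\cap B_r)}{\mc H^4(\Pi\cap B_r)}-2\leq\frac{C}{|\log r|^2}\,.
\]
\end{enumerate}
In particular, the origin is an isolated branch point of $\Sigma$, and it is slow.
\end{theorem}

The construction starts from the idea with which Guerra, Lamy and Zemas \cite{GLZ} found degenerate solutions of the $H$-system. Along a branched cover $\omega\colon\S^2\to\S^2$, they identify the unexpected Jacobi fields as normal fields, given by solutions of
\begin{equation}\label{eq:schr}
\Delta f+|\n\omega|^2f=0
\end{equation}
which are not combinations of the components of $\omega$. Such \textit{non-trivial} solutions are created by the branching, and they had been classified in \cite{EK,MR}. Now let $\omega$ be a branched cover of $\S^{m-1}$, with the pullback metric. Then \eqref{eq:schr} is also the linearized minimal surface equation for $\omega$ inside a larger sphere, and the cone over $\omega$ is a plane with multiplicity. Trivial solutions tilt this plane. Non-trivial ones bend it, and in the linear approximation the bending is the same at all scales, so that the rate of decay is decided by the nonlinear terms.

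For $m=3$ and covers of genus zero, non-trivial solutions come in pairs which are tangent to families of minimal spheres in higher codimension \cite{Ejiri}. We therefore take $m=4$, and the double cover of $\S^3$ branched along $\{z_1z_2=0\}$. The two complex components of \eqref{eq:phi} are harmonic, so they give two pairs of non-trivial solutions. Each pair is again tangent to a family of minimal cones, namely $\{w_1^2=\e^2z_1z_2\}$ and $\{w_2^2=\e^2z_1\bar z_2\}$. These families are holomorphic for different complex structures, however, and using both pairs at once leaves an error of order $\e^3$. We compensate for it by letting $\e$ drift with the scale.

The principle that non-integrable Jacobi fields produce logarithmic rates is due to Adams and Simon \cite{AS}; see also Gulliver and White \cite{GW}. Their constructions require a smooth cross-section and small $C^1$ perturbations of it. Here the cross-section is branched and $\n\phi$ is unbounded, as it must be in view of \cite{BMW}. The same feature appears in \cite{GLZ,MR}, where the Gauss parametrization $f\omega+\n f$ of a non-trivial solution has poles. We use instead the symmetry reduction of Hsiang and Lawson \cite{HL}, together with explicit barriers which remain valid up to the branching set.

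Theorem \ref{thm:main} has two consequences. The first shows that the phenomenon occurs with every multiplicity not covered by Theorem \ref{thm:allard}.

\begin{corollary}[Other dimensions and multiplicities]\label{cor:all}
For all $m,n\geq4$ and $Q\geq2$ there is a stationary integral $m$-varifold $V$ in a ball of $\R^{m+n}$ with a flat point of multiplicity $Q$ at which $\E(V,r)$ is comparable to $|\log r|^{-1}$. In particular, $\int_0\E(V,r)\,\frac{\mathrm dr}{r}=\infty$.
\end{corollary}

The second shows that $\Sigma$ minimizes area up to an error which is quadratic in the excess.

\begin{corollary}[Almost minimality]\label{cor:almost}
The blow-up $\phi$ of $\Sigma$ minimizes the Dirichlet energy among two-valued maps. Moreover, there is $C>0$ such that, for all small $r$,
\[
\mc H^4(\Sigma\cap B_r)\leq\big(1+C\,\E(\Sigma,r)^2\big)\,\mathbf M(T)
\]
for every compactly supported integral current $T$ with the same boundary as $\Sigma\cap B_r$.
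\end{corollary}

We do not prove that $\Sigma$ is area-minimizing. Thus we do not decide whether minimizing currents can have branch points of singularity degree one, although $\Sigma$ is a natural candidate. Our construction also gives no information in dimensions $m\leq3$ or codimensions $n\leq 3$.

\section{Construction of a slow flat point}

We begin by reducing the problem to one for surfaces in the octant $\mc O:=(0,\infty)^3$, whose points we write as $p=(x,y,\rho)$. Let $\T$ be the quotient of $\R^2$ by the lattice spanned by $(\pi,\pi)$ and $(\pi,-\pi)$; its area is $2\pi^2$. The map
\begin{equation}\label{eq:Gamma}
\Gamma(p,\alpha,\beta):=\Big(xe^{2i\alpha},\ ye^{2i\beta},\ \frac{\rho}{\sqrt2}e^{i(\alpha+\beta)},\ \frac{\rho}{\sqrt2}e^{i(\alpha-\beta)}\Big)
\end{equation}
embeds $\mc O\times\T$ in $\R^8$, satisfies $|\Gamma|=|p|$, and induces the metric
\[
\mathrm dx^2+\mathrm dy^2+\mathrm d\rho^2+(4x^2+\rho^2)\d\alpha^2+(4y^2+\rho^2)\d\beta^2\,.
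\]
Thus the \textit{lift} $\widehat M:=\Gamma(M\times\T)$ of a surface $M\subset\mc O$ satisfies
\begin{equation}\label{eq:W}
\mc H^4(\widehat M)=2\pi^2\int_MW\d\mc H^2\,,\qquad W:=\sqrt{(4x^2+\rho^2)(4y^2+\rho^2)}\,.
\end{equation}
Every lift is invariant under the linear isometric action of $\T$ on $\R^8$ given by the four phases in \eqref{eq:Gamma}.

\begin{lemma}\label{lem:lift}
If a smooth embedded surface $M\subset\mc O$ is critical for $\int_MW\d\mc H^2$, then $\widehat M$ is a minimal submanifold of $\R^8$.
\end{lemma}

\begin{proof}
The lift is also invariant under the isometries $(z,w)\mapsto(\bar z,\bar w)$ and $(z,w)\mapsto(z_1,\bar z_2,w_2,w_1)$. Both fix the points $\Gamma(p,0,0)$, and hence also the mean curvature vector $H$ of $\widehat M$ at these points. Their common fixed subspace is spanned by $\partial_x\Gamma,\partial_y\Gamma,\partial_\rho\Gamma$ at $\alpha=\beta=0$. By $\T$-invariance it follows that $H=\mathrm d\Gamma(\xi)$ everywhere, for a normal vector field $\xi$ along $M$. Varying $M$ in the direction $\eta\xi$, where $\eta\geq0$ has compact support, and using \eqref{eq:W}, we obtain $\int_{\widehat M}\eta|H|^2=0$.
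\end{proof}

The graph of $\e\phi$ over $\{z_1z_2\neq0\}$ is the lift of the level set $\{e^{-F}=2\e^2\}$, where
\[
F:=\log\frac{xy}{\rho^2}\,.
\]
To compute with perturbations of $F$ we use the coordinates
\[
t:=-\log|p|\,,\qquad s:=\frac{x^2-y^2}{|p|^2}\,,\qquad h:=\frac{\rho^2}{|p|^2}\,,
\]
and the auxiliary functions
\[
a:=\frac{4x^2y^2}{|p|^4}=(1-h)^2-s^2\,,\qquad b:=1-h-s^2\,,\qquad k:=\frac{h^2}{4b}\,.
\]
They satisfy
\begin{equation}\label{eq:ab}
b=a+h(1-h)\,,\qquad h=\tfrac12e^{-F}\sqrt a\,,\qquad \tfrac14h^2\leq k\leq\tfrac1{16}e^{-2F}\,.
\end{equation}
Since $W^2=|p|^4(4b+h^2)$, we also have
\begin{equation}\label{eq:Z}
W=|Z|\sqrt{1+k}\,,\qquad\text{where }\ Z:=2xy\rho\,\n F=2(y\rho,\ x\rho,\ -2xy)\,.
\end{equation}
For functions $f,g$ on $\mc O$ we set
\[
[f,g]:=|p|^2\,\n f\cdot\n g\,,\qquad \mc Lf:=\frac{|p|^2}{xy\rho}\dv(xy\rho\,\n f)\,.
\]
Direct differentiation gives
\begin{equation}\label{eq:table}
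\begin{gathered}
{[t,t]}=1\,,\qquad [t,s]=[t,h]=[F,t]=[F,s]=0\,,\qquad [F,h]=-4\,,\\
[s,s]=4b\,,\qquad [s,h]=-4sh\,,\qquad [h,h]=4h(1-h)\,,\\
\mc LF=0\,,\qquad \mc Lt=-4\,,\qquad \mc Ls=-12s\,,\qquad \mc Lh=4-12h\,,
\end{gathered}
\end{equation}
as well as
\begin{equation}\label{eq:FF}
\frac1{[F,F]}=\frac{ah}{4b}=\frac h4-(1-h)k\,.
\end{equation}
Up to a positive factor, the weighted mean curvature of the level sets of a function $G$ is
\[
\mc M[G]:=\frac{|p|^2|\n G|}{W}\dv\Big(W\frac{\n G}{|\n G|}\Big)\,.
\]
By \eqref{eq:Z} this can be written as
\begin{equation}\label{eq:M}
\mc M[G]=\mc LG-\frac{[G,J]}{2J}\,,\qquad\text{where }\ J:=\frac{[G,G]}{(1+k)[F,F]}\,.
\end{equation}
For example, $\mc M[F]=-2\partial_hk/(1+k)<0$, so none of the graphs of $\e\phi$ with $\e>0$ is minimal. The next lemma provides one of the terms with which we correct this error.

\begin{lemma}\label{lem:sigma}
There is $\sigma\in C^\infty((-1,1))$ such that $\sigma$, $\sigma'$ and $\sqrt{1-s^2}\,\sigma''$ are bounded and
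\begin{equation}\label{eq:sigma}
4(1-s^2)\sigma''-12s\sigma'=\frac34\sqrt{1-s^2}-\frac2\pi\,.
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{eq:sigma} holds if we define $\sigma$ by $\sigma(0)=0$ and
\[
4(1-s^2)^{3/2}\sigma'(s)=\int_{-1}^s\Big(\frac34(1-\xi^2)-\frac2\pi\sqrt{1-\xi^2}\Big)\d\xi\,.
\]
The integral vanishes at $s=1$ as well as at $s=-1$. Hence, near $s=\pm1$, it is $(1\mp s)^{3/2}$ times an analytic function of $\sqrt{1\mp s}$. So $\sigma'$ is an analytic function of $\sqrt{1\mp s}$ there, and the bounds follow.
\end{proof}

For large $t$ we now define
\begin{equation}\label{eq:G}
\lambda_\pm(t):=\frac{t\pm\sqrt t}{2\pi}\,,\qquad
\psi_\pm:=\frac h8+\frac{\sigma(s)}{\lambda_\pm(t)}-\log\lambda_\pm(t)\,,\qquad G_\pm:=F+\psi_\pm\,.
\end{equation}
We work in $D:=\mc O\cap B_{r_0}$, and we denote the region between the two zero sets by
\[
K:=\{p\in D:G_+(p)\leq0\leq G_-(p)\}\,.
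\]
All error terms in the next statement and its proof are uniform in $s$ and $h$.

\begin{proposition}[Barriers]\label{prop:barriers}
If $r_0$ is small enough, then:
\begin{enumerate}
\item\label{it:order} $0<\psi_--\psi_+\leq Ct^{-1/2}$ in $D$;
\item\label{it:K} in $K$ we have
\[
e^{-F}=\frac{2\pi}t\big(1+O(t^{-1/2})\big)\,,\qquad h=O(t^{-1})\,,\qquad k=O(t^{-2})\,,\qquad[\psi_\pm,\psi_\pm]=O(t^{-1})\,;
\]
\item\label{it:sign} on $D\cap\{G_\pm=0\}$ we have $\n G_\pm\neq0$ and $\pm\mc M[G_\pm]>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Claim \ref{it:order} holds since $\psi_--\psi_+=2t^{-1/2}+O(t^{-3/2})$. In $K$ we have $\psi_+\leq-F\leq\psi_-$, so $e^{-F}=O(t^{-1})$, and \eqref{eq:ab} gives the bounds on $h$ and $k$. It follows that
\begin{equation}\label{eq:epsi}
e^{\psi_\pm}=\lambda_\pm^{-1}\big(1+O(t^{-1})\big)\quad\text{in }K\,,
\end{equation}
which gives the expansion of $e^{-F}$. From now on we omit the subscript $\pm$. In the coordinates $(t,s,h)$ we have $\psi_h=1/8$ and $\psi_s,\psi_t=O(t^{-1})$. Thus, by \eqref{eq:table},
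\begin{equation}\label{eq:mu}
[\psi,\psi]=\frac h{16}+\mu\,,\qquad\mu:=-\frac{h^2}{16}-sh\psi_s+4b\psi_s^2+\psi_t^2=O(t^{-2})\quad\text{in }K\,.
\end{equation}
This proves \ref{it:K}.

For \ref{it:sign} we estimate the two terms in \eqref{eq:M} at a point of $\{G=0\}$. Since $[G,G]=[F,F]-1+[\psi,\psi]$, formulas \eqref{eq:FF} and \eqref{eq:mu} give the identity
\begin{equation}\label{eq:J}
J=\Big(1-\frac h8\Big)^2+R\,,\qquad R:=\frac1{1+k}\Big(\frac{h\mu}4-(1-h)k\mu-\frac{52-3h}{64}\,hk\Big)\,.
\end{equation}
Here $R=O(t^{-3})$. In particular $J>0$, and so $\n G\neq0$. To differentiate \eqref{eq:J} along $\n G$, we first note that
\begin{align*}
[G,h]&=-4+\tfrac12h(1-h)-4sh\psi_s=-4\big(1-\tfrac h8\big)+O(t^{-2})\,,\\
[G,s]&=-\tfrac12sh+4b\psi_s=O(1-s^2)\,,\qquad\quad[G,t]=\psi_t=O(t^{-1})\,,
\end{align*}
where we used $b+h=1-s^2$. In particular $[G,b]=O(1)$. As $h\leq2b$ by \eqref{eq:ab}, we get $[G,k]=O(h/b)$, and hence
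\[
[G,k]=O(1)\,,\qquad h\,[G,k]=O(k)=O(t^{-2})\,.
\]
By Lemma \ref{lem:sigma} the product $\sigma''[G,s]$ is bounded. Thus $[G,\psi_s]$ and $[G,\psi_t]$ are $O(t^{-1})$, and so is $[G,\mu]$. It follows that $[G,h\mu]$, $[G,k\mu]$ and $[G,hk]$ are all $O(t^{-2})$, and therefore so is $[G,R]$. We conclude that $[G,J]=(1-h/8)^2+O(t^{-2})$, that is,
\begin{equation}\label{eq:first}
\frac{[G,J]}{2J}=\frac12+O(t^{-2})\,.
\end{equation}

For the other term, \eqref{eq:table} gives
\[
\mc LG=\frac12-\frac32h+\frac{4b\sigma''-12s\sigma'}{\lambda}+\frac{4\lambda'}\lambda+O(t^{-2})\,.
\]
By \eqref{eq:ab} we have $h\leq Ct^{-1}\sqrt{1-s^2}$, so $h\sigma''=O(t^{-1})$ and we may replace $b$ by $1-s^2$ in this formula. Moreover $0\leq\sqrt{1-s^2}-\sqrt a\leq2h/\sqrt a=e^{-F}$. Since $e^{-F}=e^\psi$ on $\{G=0\}$, we deduce from \eqref{eq:ab} and \eqref{eq:epsi} that
\[
h=\frac{\sqrt{1-s^2}}{2\lambda}+O(t^{-2})\,.
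\]
Inserting this and \eqref{eq:sigma}, and subtracting \eqref{eq:first}, we arrive at
\[
\mc M[G_\pm]=\frac1{\lambda_\pm}\Big(4\lambda_\pm'-\frac2\pi\Big)+O(t^{-2})=\pm2t^{-3/2}+O(t^{-2})\,.\qedhere
\]
\end{proof}

We will minimize the weighted area between the two barriers. To control the minimizer we use the functions
\[
u:=2x^2+\rho^2\,,\qquad v:=2y^2+\rho^2\,,\qquad\text{which satisfy }\ \n u\times\n v=-4Z\,.
\]
For fixed $u,v>0$, the function $F$ decreases from $+\infty$ to $-\infty$ as $\rho^2$ runs through $(0,\min\{u,v\})$. Hence $(u,v,F)$ are coordinates, in which
\[
D=\Lambda\times\R\,,\qquad\Lambda:=\{(u,v):u,v>0,\ u+v<2r_0^2\}\,.
\]
The vertical lines are integral curves of $\n F$, and the flux form of $Z$ is $\frac14\d u\wedge\mathrm dv$ up to sign.

Let $E_\pm:=D\cap\{G_\pm>0\}$. We call a set $E$ of locally finite perimeter in $D$ \textit{admissible} if
\[
E_+\subset E\subset E_-\qquad\text{and}\qquad P(E):=\int_{D\cap\partial^*E}W\d\mc H^2<\infty\,.
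\]
Let $\nu$ be its inner unit normal. The indicator of $E$ goes from $0$ to $1$ on each vertical line. Thus, for every Borel set $A\subset\Lambda$, of area $|A|$,
\begin{equation}\label{eq:flux}
\int_{(A\times\R)\cap\partial^*E}Z\cdot\nu\d\mc H^2=\frac{|A|}4\,.
\end{equation}
So minimizing $P(E)$ is the same as minimizing $\mc D(E;\Lambda)$, where
\[
\mc D(E;A):=\int_{(A\times\R)\cap\partial^*E}(W-Z\cdot\nu)\d\mc H^2\,.
\]
The last integrand is non-negative, by \eqref{eq:Z}.

Our competitors will come from the following observation. Let $\psi$ be smooth with $\psi_+\leq\psi\leq\psi_-$, let $A\subset\Lambda$ be open, and suppose that for some $\vartheta\leq1/2$ we have
\begin{equation}\label{eq:theta}
|\n\psi|\leq\vartheta|\n F|\quad\text{and}\quad k\leq\vartheta^2\qquad\text{in }K\cap(A\times\R)\,.
\end{equation}
The zeros of $F+\psi$ lie in $K$, and over $A$ its vertical derivative is positive at each of them. Hence they form a smooth graph over $A$. The angle between $Z$ and the normal of this graph has sine at most $\vartheta$, so $W\leq(1+C\vartheta^2)Z\cdot\nu$ on it. Therefore
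\begin{equation}\label{eq:competitor}
\mc D\big(\{F+\psi>0\};A\big)\leq C\vartheta^2|A|\,.
\end{equation}
We also record that, by Proposition \ref{prop:barriers}\ref{it:K},
\begin{equation}\label{eq:gradients}
|\n F|^{-1}\leq\rho\leq C|p|\,t^{-1/2}\,,\qquad|\n\psi_\pm|\leq C|p|^{-1}t^{-1/2}\qquad\text{in }K\,.
\end{equation}

\begin{lemma}\label{lem:min}
For small $r_0$ there is an admissible set $E$ which minimizes $P$. Its boundary in $D$ is a smooth embedded surface $M\subset K$, which is closed in $D$ and critical for $\int_MW\d\mc H^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:gradients} and \eqref{eq:competitor} the set $E_+$ is admissible. A minimizer $E$ then exists, by local compactness in $BV$ and lower semicontinuity. Let $M$ be the support in $D$ of its perimeter measure; clearly $M\subset K$.

We check that $M$ does not touch the barriers, by the usual subcalibration argument, cf.\ \cite{DPP}. Let $p\in D$ with $G_+(p)=0$. By Proposition \ref{prop:barriers} there is a ball $B'\Subset E_-$ around $p$ on whose closure $\n G_+\neq0$ and $\mc M[G_+]>0$. The same holds for $G:=G_++\eta$, if $\eta\in C_c^\infty(B')$ is small in $C^2$. We take $\eta\geq0$ with $\eta(p)>0$. Then $E':=E\cup\{G>0\}$ is admissible and $E'\setminus E\Subset B'$. The divergence theorem gives
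\[
\int_{E'\setminus E}\dv\Big(W\frac{\n G}{|\n G|}\Big)\leq P(E)-P(E')\leq0\,.
\]
Since the integrand is positive, $E'\setminus E$ is a null set. Thus $E$ contains almost all of a neighborhood of $p$, and $p\notin M$. The same argument, applied to complements, deals with $\{G_-=0\}$.

Near each point of $M$, the set $E$ is therefore an unconstrained minimizer of the perimeter for the smooth metric $W|\mathrm dp|^2$. In ambient dimension at most seven, such a set has a smooth embedded boundary \cite[Section~37]{SimonGMT}.
\end{proof}

We fix $E$ and $M$ as in Lemma \ref{lem:min}. Away from the origin, $\rho^2/(xy)$ is locally bounded above and below in $K$, up to $\partial\mc O$. Hence $M$ can approach $\partial\mc O$ only along the $x$-axis and the $y$-axis. The next lemma gives sharp area bounds near the origin and near these axes.

\begin{lemma}\label{lem:area}
For small $r>0$ we have
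\begin{equation}\label{eq:origin}
\frac{r^4}2\leq\int_{M\cap B_r}W\d\mc H^2\leq\Big(\frac12+\frac C{|\log r|^2}\Big)r^4\,.
\end{equation}
If $p_0=(0,\ell,0)$ or $p_0=(\ell,0,0)$ with $0<\ell<r_0$, then, locally uniformly in $\ell$,
\begin{equation}\label{eq:axis}
\int_{M\cap B_r(p_0)}W\d\mc H^2\leq\frac43\ell r^3+O(r^4)\qquad\text{as }r\to0\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $g$ be a smooth function on $D$ which depends only on $(u,v)$ and satisfies $|\n g|\leq2$, and let $A_r:=\{g<r\}\subset\Lambda$. Fix a smooth $\chi\colon\R\to[0,1]$ which equals $0$ on $(-\infty,1]$ and $1$ on $[3/2,\infty)$. We set
\[
\psi:=\psi_++\chi(g/r)(\psi_--\psi_+)\,,\qquad\widetilde E:=\{F+\psi>0\}\,.
\]
The set $E\cap\widetilde E$ lies between $E_+$ and $E_-$. It agrees with $\widetilde E$ over $A_r$ and with $E$ outside $A_{3r/2}\times\R$. Up to a null set, its reduced boundary is contained in those of $E$ and $\widetilde E$, with the same normals. Thus the minimality of $E$ gives
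\[
\mc D(E;\Lambda)\leq\mc D(E;\Lambda\setminus A_r)+\mc D(\widetilde E;A_{2r})\,.
\]
Consequently, if \eqref{eq:theta} holds with $A=A_{2r}$, then \eqref{eq:flux} and \eqref{eq:competitor} yield
\begin{equation}\label{eq:comparison}
0\leq\int_{M\cap\{g<r\}}W\d\mc H^2-\frac{|A_r|}4\leq C\vartheta^2|A_{2r}|\,.
\end{equation}

For \eqref{eq:origin} we take $g=|p|=\sqrt{(u+v)/2}$, so that $|A_r|=2r^4$. By Proposition \ref{prop:barriers} and \eqref{eq:gradients}, condition \eqref{eq:theta} holds with $\vartheta=C/|\log r|$.

For \eqref{eq:axis} we consider $p_0=(0,\ell,0)$; in the other case one exchanges $x$ and $y$. We take
\[
g=\Big(u+\big(\sqrt{v/2}-\ell\big)^2\Big)^{1/2}\,,\qquad\text{so that }\ |A_r|=\frac{16}3\ell r^3\,.
\]
In $K\cap\{g<2r\}$ we have $x\leq C\rho^2\leq Cr^2$, with constants which now depend on $\ell$. So in this set $|\n F|\geq1/x\geq cr^{-2}$, while $|\n\psi|\leq C/r$ and $k\leq h/2\leq Cr^2$. Thus \eqref{eq:theta} holds with $\vartheta=Cr$. Finally, the bound $x\leq C\rho^2$ also gives $g=|p-p_0|+O(|p-p_0|^2)$ in $K$, and so \eqref{eq:axis} follows from \eqref{eq:comparison}.
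\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mc B:=\{(z,0):z_1z_2=0\}$. By Lemmas \ref{lem:lift} and \ref{lem:min}, $\widehat M$ is an embedded, oriented minimal submanifold which is closed in $B_{r_0}\setminus\mc B$. It has finite area, so it defines an integral varifold $V$ in $B_{r_0}$.

We first show that $V$ is stationary. By \eqref{eq:axis} and a covering argument, the $r$-neighborhood of a compact subset of $(\mc B\cap B_{r_0})\setminus\{0\}$ has mass $O(r^2)$. Cutting off a test vector field in this neighborhood changes the first variation by $O(r)$. Hence $V$ is stationary in $B_{r_0}\setminus\{0\}$. By \eqref{eq:origin} the same argument applies at the origin.

Next we show that $V$ is regular away from the origin. Let $\gamma\subset\mc B$ be a $\T$-orbit of radius $\ell\in(0,r_0)$ in the support of $V$. The density $\theta\geq1$ of $V$ is constant along $\gamma$. Write $\delta:=\dist(\cdot,\gamma)$, and let $\omega_j$ be the volume of the unit ball in $\R^j$. By \eqref{eq:W} and \eqref{eq:axis},
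\begin{equation}\label{eq:tube}
\|V\|(\{\delta<r\})\leq(1+O(r))\,2\pi\ell\,\omega_3r^3\,.
\end{equation}
If $\delta(X)<r$, then the arc $\gamma\cap B_r(X)$ has length at most $(2+O(r))\sqrt{r^2-\delta(X)^2}$. The monotonicity formula and Fubini's theorem therefore give
\begin{align*}
2\pi\ell\,\theta\,\omega_4r^4&\leq\int_\gamma\|V\|(B_r(q))\d\mc H^1(q)\\
&\leq(2+O(r))\int_{\{\delta<r\}}\sqrt{r^2-\delta^2}\d\|V\|\leq(1+O(r))\,2\pi\ell\,\omega_4r^4\,.
\end{align*}
In the last step we used \eqref{eq:tube} at all radii less than $r$, and the fact that $2\sqrt{r^2-|\xi|^2}$ has integral $\omega_4r^4$ over the ball of radius $r$ in $\R^3$. Thus $\theta=1$. By Theorem \ref{thm:allard}, $\Sigma:=\operatorname{spt}\|V\|\setminus\{0\}$ is a properly embedded minimal submanifold of $B_{r_0}\setminus\{0\}$. The orientation of $\widehat M$ extends across $\Sigma\cap\mc B$, which has codimension at least two in $\Sigma$.

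We turn to \ref{it:shape}. Fix small $x,y>0$. As $\rho$ increases from $0$ to $\sqrt{xy}$, the point $(x,y,\rho)$ moves from $E_+$ to $D\setminus E_-$, so it crosses $M$. Hence $\Sigma$ has points over every small $z$ with $z_1z_2\neq0$ and, being closed, over every small $z\neq0$. The symmetry $w\mapsto-w$ is the action of $(\pi,0)\in\T$. The expansion of $\e$ follows from $M\subset K$, Proposition \ref{prop:barriers}\ref{it:K} and the relation $2\e^2=e^{-F}$.

In particular, every tangent cone at $0$ is supported in $\Pi$, and by the constancy theorem it is a multiple of $\Pi$. By \eqref{eq:W} and \eqref{eq:origin},
\[
\pi^2r^4\leq\mc H^4(\Sigma\cap B_r)\leq\big(\pi^2+C|\log r|^{-2}\big)r^4\,.
\]
As $\omega_4=\pi^2/2$, this proves \ref{it:cone} and the last inequality in \ref{it:rate}.

To compute the excess, note that $\T$ acts on the four complex coordinate lines of $\R^8$ by non-trivial characters, no two of which are equal or conjugate. So $\Sigma\cap B_r$ has barycenter $0$, and each of these lines is contained in an eigenspace of its matrix of second moments. For small $r$ the larger eigenvalues belong to the $z$-lines, by \ref{it:cone}. Hence the plane which is optimal for the excess is $\Pi$. On $\Sigma$ we have $|w|^2=e^{-F}|z_1||z_2|$. Using \ref{it:cone} and Proposition \ref{prop:barriers}\ref{it:K}, we find
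\[
\lim_{r\to0}|\log r|\,\E(\Sigma,r)=2\pi\cdot2\int_{\Pi\cap B_1}|z_1||z_2|\d\mc H^4=4\pi\cdot\frac{\pi^3}{24}=\frac{\pi^4}6\,.
\]
Finally, \eqref{eq:ab} and \eqref{eq:Z} give $W-Z\cdot\nu\geq W-|Z|\geq c\,h^2W$ on $M$. Since $h\geq|w|^2/r^2$ in $B_r$, we conclude from \eqref{eq:flux} and the Cauchy--Schwarz inequality that
\[
\mc H^4(\Sigma\cap B_r)-\pi^2r^4\geq\frac c{r^4}\int_{\Sigma\cap B_r}|w|^4\d\mc H^4\geq c\,r^4\,\E(\Sigma,r)^2\,.
\]
This completes the proof of \ref{it:rate}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
We regard $\Sigma\times\R^{m-4}$ as a varifold in a ball of $\R^{m+n}$, and we add $Q-2$ copies of the plane $L:=\Pi\times\R^{m-4}$. The sum is stationary, and its tangent cone at $0$ is $L$ with multiplicity $Q$. It is invariant under $\T\times O(m-4)$, so as in the previous proof $L$ is optimal for the excess at small scales. The ball $B_r$ lies between two products of balls of radii $r/2$ and $r$, and so the claim follows from Theorem \ref{thm:main}\ref{it:rate}.
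\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:almost}]
A multi-valued map whose graph is an irreducible complex variety minimizes the Dirichlet energy \cite{Almgren,Spadaro}. This applies to each of the two complex components of $\phi$, after replacing $z_2$ by $\bar z_2$ for the second one. The energy of any competitor for $\phi$ is the sum of the energies of its two components, so $\phi$ is minimizing too.

For the second claim, let $\kappa_{z_j}$ and $\kappa_{w_j}$ be the area forms of the complex coordinate lines, and set
\begin{align*}
\Omega&:=(\kappa_{z_1}+\kappa_{w_1}+\kappa_{w_2})\wedge(\kappa_{z_2}+\kappa_{w_1}-\kappa_{w_2})\\
&\phantom{:}=\kappa_{z_1}\wedge\kappa_{z_2}+(\kappa_{z_2}+\kappa_{z_1})\wedge\kappa_{w_1}+(\kappa_{z_2}-\kappa_{z_1})\wedge\kappa_{w_2}\,.
\end{align*}
We claim that $\Omega$ has comass at most one. By density it suffices to test it on the graph of a real linear map $(A_1,A_2)\colon\Pi\to\C\times\C$. Let $P_i:=A_i^{T}A_i$ and $j_i:=|A_i^*\kappa_{w_i}|$. By Wirtinger's inequality, the pullback of $\Omega$ to $\Pi$ has norm at most $1+j_1+j_2$. On the other hand, $\tr P_i\geq2j_i$ and $e_2(P_i)=j_i^2$, where $2e_2(P):=(\tr P)^2-|P|^2$. The form $e_2$ is Lorentzian, so $\sqrt{e_2}$ is superadditive on non-negative matrices. Hence
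\[
\det(I+P_1+P_2)\geq1+\tr(P_1+P_2)+e_2(P_1+P_2)\geq(1+j_1+j_2)^2\,,
\]
which proves the claim.

From \eqref{eq:Gamma} we compute $\Gamma^*\Omega=\frac14\d u\wedge\mathrm d\alpha\wedge\mathrm dv\wedge\mathrm d\beta$. By \eqref{eq:flux}, the integral of $\Omega$ over $\Sigma\cap B_r$ therefore has absolute value $\pi^2r^4$. Since $\Omega$ is exact, every $T$ as in the statement satisfies $\mathbf M(T)\geq|T(\Omega)|=\pi^2r^4$. The conclusion follows from Theorem \ref{thm:main}\ref{it:rate}.
\end{proof}

\end{document}
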